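\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\R{{\mathbb R}}
\def\one{{\mathbf 1}}
\def\eps{\varepsilon}
\def\val{{\rm val}}
\def\HH{{\cal H}}
\def\VV{{\cal V}}
\newcommand{\unl}[1]{[\![#1]\!]}

\title{Forced Computations and a Universality Theorem\\ for Sums of Squares of Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Lov\'asz and Szegedy proved that every valid linear inequality between
subgraph densities is a limit of sums of squares. Hatami and Norin showed
that it need not be a sum of squares itself. We show that the gap between
the two notions can be prescribed at will. Given an open convex set $A$ and
a compact convex set $B$ with $\emptyset\ne A\subseteq B\subseteq\R^d$, we
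construct a family of inequalities, depending affinely on a point of $\R^d$,
that is valid exactly on $B$ and is a sum of squares exactly on $A$. The
graphs involved depend only on $d$. The coefficients can be chosen rational
if and only if $A$ is effectively open and $B$ is effectively closed.

It follows that no algorithm decides whether an inequality has a
sum-of-squares proof, even on a single line of valid and tight inequalities.
Furthermore, no decidable class of valid inequalities contains all sums of
squares, and no effective proof system admits a version of the weak
Positivstellensatz with relative error.
\end{abstract}

\tableofcontents

\section{Introduction}

How much of extremal graph theory follows from the Cauchy--Schwarz
inequality? Graph algebras \cite{FLS} and flag algebras \cite{Raz} make this
question precise. A linear inequality between homomorphism densities is a
quantum graph, and a proof by Cauchy--Schwarz is a representation of this
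quantum graph as a sum of squares. The weak Positivstellensatz of Lov\'asz
and Szegedy \cite{LSz} says that every valid inequality has such a proof up
to an arbitrarily small additive error.

Hatami and Norin \cite{HN} proved that the error cannot be removed, and that
the validity of an inequality is undecidable. Blekherman, Raymond, Singh and
Thomas \cite{BRST1,BRST2} found small valid inequalities that are not sums of
squares, even with denominators. Undecidability was later proved for weighted
graphs \cite{BRW}, for tournaments \cite{CLMW}, and for comparing Tur\'an
densities of hypergraphs \cite{LL}. These results do not tell us
\emph{which} inequalities are sums of squares. One could still hope that they
form a recognizable class, so that a search for a flag algebra proof could at
some point be declared hopeless.

Our main result (Theorem \ref{THM:MAIN}) shows that there is no such
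description. In any affine family of inequalities, the valid ones form a
closed convex set, and the sums of squares form a convex subset of it. We
prove that every compact convex set, together with every nonempty open convex
subset of it, arises in this way. One finite list of graphs serves for all
pairs of sets in a given dimension. We also determine which pairs arise from
families with rational coefficients.

We give three applications. First, being a sum of squares is undecidable,
even for inequalities on a fixed line that are all known to be valid and
tight. In particular, there is no computable bound on the size of a smallest
certificate. Second, no decidable class lies between the sums of squares and
the valid inequalities. So provability remains undecidable when denominators,
variational arguments or any other sound rules are added. Third, there are
two nonnegative quantum graphs for which the best constant in $x\ge sy$ is not
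computable. Thus the additive error in the weak Positivstellensatz cannot be
replaced by a relative error in any effective proof system. The graphs in our
construction are large, and the results say nothing about any particular
classical extremal problem.

The main tool (Theorem \ref{THM:FORCE}) is one density equation that forces a
graphon to contain the run of a Turing machine, with a polynomial stability
bound. Universal forcing constructions are due to Cooper, Kr\'al' and Martins
\cite{CKM}, who also simulated Turing machines in an early version of their
paper, and to Grzesik, Kr\'al' and L.~M.~Lov\'asz \cite{GKL}. We force only a
homomorphic image of a tiling, which keeps the construction short and gives
the stability bound. Recognizing parts by their degrees is taken from
\cite{GKV}. The idea of excluding a sum of squares by specializing to a
polynomial of Motzkin type comes from \cite{HN}. Our way of producing sums of
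squares follows the spirit of Scheiderer's local-global principle \cite{Sch}.

\section{Preliminaries}

\subsection{Graphons and quantum graphs}

Graphs are finite and simple. A {\it graphon} is a symmetric measurable
function $W:[0,1]^2\to[0,1]$, and
\[
t(F,W)=\int_{[0,1]^{V(F)}}\prod_{ij\in E(F)}W(v_i,v_j)\,dv .
\]
A {\it $W$-random graph} is obtained by choosing its nodes independently and
uniformly from $[0,1]$, and joining $v$ and $w$ with probability $W(v,w)$,
independently for all pairs.

A {\it quantum graph} is a real linear combination of graphs, where we
identify graphs that differ only in isolated nodes. It is {\it rational} if
its coefficients are rational. With disjoint union as product, quantum graphs
form an algebra, and each $t(\cdot,W)$ is a homomorphism from this algebra to
$\R$. We write $x\ge0$, and call $x$ {\it valid}, if $t(x,W)\ge0$ for every
graphon $W$. This is equivalent to the same inequality for all finite graphs.
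We write $x>0$ if $t(x,W)>0$ for every $W$. The space of graphons with the
cut distance is compact, and each $t(x,\cdot)$ is continuous on it
\cite{Lov}.

\subsection{Sums of squares}

In a {\it $k$-labeled graph}, $k$ of the nodes carry the labels $1,\dots,k$.
Two such graphs are multiplied by gluing them along equal labels and
suppressing multiple edges. For a linear combination $y$ of $k$-labeled
graphs, let $\unl{y}$ be the quantum graph obtained by forgetting the labels.
Let $\Sigma$ be the set of {\it sums of squares}
$\unl{y_1^2}+\dots+\unl{y_r^2}$, with any number of labels. The set $\Sigma$
is a convex cone. It is closed under multiplication, since
$\unl{y^2}\,\unl{z^2}=\unl{(yz)^2}$ when $y$ and $z$ are given disjoint sets
of labels.

The {\it size} of such a certificate is the largest number of nodes of a
graph occurring in the $y_i$. Whether a rational quantum graph has a
certificate of a given size is a semidefinite feasibility problem, and so it
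is decidable by Tarski's theorem.

Conditioning on the labeled nodes and the edges between them gives
\begin{equation}\label{EQ:SQ}
t(\unl{y^2},W)=\sum_G\int_{[0,1]^k}\prod_{ij\in E(G)}W(v_i,v_j)
\prod_{ij\notin E(G)}\bigl(1-W(v_i,v_j)\bigr)\,t_{G,v}(y,W)^2\,dv .
\end{equation}
Here $G$ ranges over the graphs on $\{1,\dots,k\}$, and $t_{G,v}(y,W)$ is
linear in $y$. For a $k$-labeled graph $F$, the number $t_{G,v}(F,W)$ is $0$
unless all edges between labeled nodes of $F$ lie in $G$. In that case it is
the integral, over the unlabeled nodes, of the product of $W$ over the other
edges. In particular, sums of squares are valid.

We quote the weak Positivstellensatz from \cite{LSz}. The norm is the sum of
the absolute values of the coefficients.

\begin{theorem}\label{THM:WEAK}
If $x\ge0$ and $\eps>0$, then $\|x-\sigma\|_1<\eps$ for some
$\sigma\in\Sigma$.
\end{theorem}

We use it in the following known form (see also \cite{NT}).

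\begin{corollary}\label{COR:STRICT}
If $x>0$, then $x\in\Sigma$.
\end{corollary}

\begin{proof}
By compactness, $x-\eps\ge0$ for some $\eps>0$. So
$x=\sigma+\eps+\sum_i\alpha_iF_i$ with $\sigma\in\Sigma$ and
$\sum_i|\alpha_i|<\eps$. It suffices to show that $1\pm F\in\Sigma$ for every
graph $F$. Let $\hat F$ be $F$ with all nodes labeled. Then
$\hat F^2=\hat F$, so $F=\unl{\hat F^2}$ and $1-F=\unl{(1-\hat F)^2}$.
\end{proof}

\subsection{Colored graphons}

Let $\Gamma$ be a finite set of colors. A {\it colored graphon} $(W,\kappa)$
is a graphon together with a measurable map $\kappa$ from a measurable subset
of $[0,1]$ to $\Gamma$. A {\it colored graph} has a color on each node. Its
density $t(F,W,\kappa)$ is defined by the same integral as $t(F,W)$, with each
$v_i$ restricted to the points that have the color of $i$. We extend this
linearly to {\it colored quantum graphs}. The next lemma replaces colors by
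degrees.

\begin{lemma}\label{LEM:COLOR}
There is a rational $e_0\in\Sigma$, and a linear map $\Phi$ from colored
quantum graphs to quantum graphs that sends every colored graph to a rational
element of $\Sigma$, with the following properties.

\smallskip
{\rm(a)} Every graphon $W$ has a coloring $\kappa$ such that for all colored
graphs $F$,
\[
|t(\Phi(F),W)-t(F,W,\kappa)|\le C_F\,t(e_0,W)^{1/2},
\]
where $C_F$ does not depend on $W$.

\smallskip
{\rm(b)} If $(U,\kappa)$ is a colored graphon whose set of colored points is
$[0,1/3)$, then there is a graphon $W$ with $t(e_0,W)=0$ and
$t(\Phi(F),W)=t(F,U,\kappa)$ for all colored graphs $F$.
\end{lemma}

\begin{proof}
Choose distinct rationals $\gamma_a\in(0,1/2)$ for $a\in\Gamma$. Put
$\delta_a=(1+\gamma_a)/3$, and let $\Delta$ consist of $1/3$, the numbers
$\delta_a$, and the numbers $(2-\gamma_a)/3$. All these are distinct. Let
$P(z)=\prod_{\delta\in\Delta}(z-\delta)$, and let $L_a$ be a rational
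polynomial that is $1$ at $\delta_a$ and $0$ on the rest of $\Delta$. Let
$D_i$ be an edge with one end labeled $i$ and the other end unlabeled. For a
colored graph $F$ whose node $i$ has color $a_i$, define
\[
e_0=\unl{P(D_1)^2},\qquad
\Phi(F)=\unl{\bigl(\hat F\textstyle\prod_iL_{a_i}(D_i)\bigr)^2}.
\]
Writing $d(v)=\int W(v,w)\,dw$, we have $t(e_0,W)=\int P(d(v))^2\,dv$ and
\[
t(\Phi(F),W)=\int\prod_{ij\in E(F)}W(v_i,v_j)\prod_iL_{a_i}(d(v_i))^2\,dv .
\]

(a) Give $v$ the color $a$ if $\delta_a$ is the point of $\Delta$ nearest to
$d(v)$, breaking ties downwards. Both
$|L_a(d(v))^2-\one_{\kappa(v)=a}|$ and ${\rm dist}(d(v),\Delta)$ vanish when
$d(v)\in\Delta$. The first is at most a constant times the second, which in
turn is at most a constant times $|P(d(v))|$. Replace the bounded factors
$L_{a_i}^2$ by indicators one at a time, and use
$\int|P(d(v))|\,dv\le t(e_0,W)^{1/2}$.

(b) For $v,w\in[0,1/3)$ write $v'=v+1/3$ and $w'=w+1/3$. For $z,z'\ge2/3$,
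put
\begin{equation}\label{EQ:EXT}
\begin{gathered}
W(v,w)=W(v',w')=U(v,w),\qquad W(v,w')=1-U(v,w),\\
W(v,z)=\gamma_{\kappa(v)},\qquad W(v',z)=1-\gamma_{\kappa(v)},\qquad W(z,z')=0,
\end{gathered}
\end{equation}
and extend by symmetry. Then $d(v)=\delta_{\kappa(v)}$,
$d(v')=(2-\gamma_{\kappa(v)})/3$ and $d(z)=1/3$, which gives the claim.
\end{proof}

\subsection{Effectively open sets}

A subset of $\R^d$ is {\it effectively open} if it is the union of a
computably enumerable family of open boxes with rational corners. Its
complement is then {\it effectively closed}. We need a standard universal
set.

\begin{lemma}\label{LEM:UNIV}
There is an effectively open set $O\subseteq\R\times\R^d$ such that every open
subset of $\R^d$ is a section $O^\theta=\{\lambda:(\theta,\lambda)\in O\}$
with $\theta\in[0,1]$. If the subset is effectively open, then $\theta$ can be
chosen rational.
\end{lemma}

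\begin{proof}
Let $Q_1,Q_2,\dots$ list the rational open boxes, and let $U_1,U_2,\dots$ be
the standard enumeration of the effectively open sets. Let $I_n$ be the set of
$\theta<1/2$ for which the fractional part of $4^n\theta$ lies in $(1/3,1)$,
and let $J_n=(1-2^{-n},1-2^{-n-1})$. Let $O$ be the union of all sets
$I_n\times Q_n$ and $J_n\times U_n$. If $\theta\in J_n$, then $O^\theta=U_n$.
If $\theta=\sum_{n\in S}2\cdot4^{-n-1}$, then $\theta\le1/6$, and the
fractional part of $4^n\theta$ lies in $[1/2,2/3]$ for $n\in S$ and in
$[0,1/6]$ otherwise. So $O^\theta=\bigcup_{n\in S}Q_n$.
\end{proof}

\section{Forcing a computation}

The following theorem is the basis of our construction. The graphon tests
whether a parameter $\lambda$ avoids a given open set $O_1$. A second
parameter $\eta$ can be positive only if $\lambda$ lies in another open set
$O_2$, and this second condition is polynomially stable.

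\begin{theorem}\label{THM:FORCE}
Let $O_1,O_2\subseteq\R^m$ be effectively open, and let $J\ge1$. There are
rational quantum graphs $e_0,\nu_1,\dots,\nu_J\in\Sigma$, and a polynomial
$e_1(\lambda,\eta)$ in $\lambda\in\R^m$ and $\eta\in\R$ whose coefficients are
rational quantum graphs, such that $e(\lambda,\eta)=e_0+e_1(\lambda,\eta)^2$
has the following properties.

\smallskip
{\rm(a)} If $t(e(\lambda,\eta),W)=0$ for some graphon $W$, then
$\lambda\notin O_1$.

\smallskip
{\rm(b)} For every $L>0$ there is a $C$ such that
$\eta^{150}\le C\,t(e(\lambda,\eta),W)$ for all graphons $W$, all
$\lambda\in[-L,L]^m\setminus O_2$ and all $\eta\in[0,L]$.

\smallskip
{\rm(c)} Let $\lambda\in[0,1]^m\setminus O_1$. Suppose that $\eta=0$, or that
$\lambda\in O_2$ and $\eta>0$ is small enough. Then there are graphons
$W_\omega$, $\omega\in[0,1]^J$, with
\[
t(e(\lambda,\eta),W_\omega)=0,\qquad t(\nu_j,W_\omega)=\omega_j\quad(j=1,\dots,J).
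\]
Moreover, $[0,1]^2$ has a finite measurable partition such that on each class,
$W_\omega$ is either independent of $\omega$, or equal to some $\omega_j$, or
equal to some $1-\omega_j$.
\end{theorem}

We first pass from the two sets to a tiling problem, then to a colored density
equation, and finally we remove the colors.

\subsection{Machines and tiles}

An {\it input} is a sequence $s=(s_1,s_2,\dots)$ of letters from $\{0,1\}^m$.
Its {\it value} is $\val(s)=\sum_i2^{-i}s_i\in[0,1]^m$. We use a Turing
machine $M$ with one two-way infinite tape. Initially the input occupies the
cells $1,2,\dots$, the other cells are blank, and the head is on cell $1$. The
machine keeps one bit in its finite control, and we call a state {\it marked}
if this bit is on. The bit is off at the start and is never switched off
again.

The machine works in stages $j=1,2,\dots$, each taking at least one step. In
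stage $j$ it computes the cube
\[
\sum_{i\le j}2^{-i}s_i+[-2^{1-j},2^{1-j}]^m
\]
and runs the enumerations of $O_1$ and $O_2$ for $j$ steps. If the cube lies
in a box listed for $O_1$, it halts. If the cube lies in a box listed for
$O_2$, it switches the bit on. The cubes shrink to $\val(s)$, and the $j$-th
cube contains all points within $\ell_\infty$-distance $2^{-j}$ of $\val(s)$.
Therefore:

\smallskip
(M1) $M$ halts if and only if $\val(s)\in O_1$.

(M2) If $\val(s)\in O_2\setminus O_1$, then all states from some step on are
marked.

(M3) If the state after $n$ steps is marked, then $O_2$ contains every point
within $\ell_\infty$-distance $2^{-n}$ of $\val(s)$.
\smallskip

We encode runs by Wang tiles in the usual manner. A {\it symbol} is a tape
letter, possibly together with a state that indicates the head. Let $a(i,j)$
be the symbol in cell $i-j$ after $j$ steps. Then $a(i,j)$ is blank for
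$i\le0$, and the head in row $j$ is at a position $i$ with $1\le i\le2j+1$.
Furthermore,
\[
a(i,j+1)=\varphi\bigl(a(i-2,j),a(i-1,j),a(i,j)\bigr)
\]
for a fixed partial function $\varphi$. We leave $\varphi$ undefined on triples
that contain a halting state or more than one state.

A {\it tile} consists of a triple of symbols, a pair of residues modulo $3$,
and two flags called {\it left} and {\it bottom}, each of which may be present
or absent. A tile with the left flag must have three blanks. A tile $\tau$
with the bottom flag but without the left flag is an {\it input tile}; the
letter of its last symbol must be some $s(\tau)\in\{0,1\}^m$. Let $\tau_0$ be
the tile with both flags and residues $(0,0)$. A tile is {\it waiting} if its
last symbol carries an unmarked state. We define a horizontal relation $\HH$
and a vertical relation $\VV$ on tiles.

\begin{itemize}
\item $(\tau,\tau')\in\HH$ if the first two symbols of $\tau'$ are the last
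two of $\tau$, the residues increase by $(1,0)$, the bottom flags agree, and
$\tau'$ has no left flag. If $\tau'$ is an input tile, we also require that its
last symbol carries the initial state when $\tau$ has the left flag, and no
state otherwise.
\item $(\tau,\tau')\in\VV$ if the last symbol of $\tau'$ is $\varphi$ of the
triple of $\tau$, the residues increase by $(0,1)$, the left flags agree, and
$\tau'$ has no bottom flag.
\end{itemize}

A {\it tiling} of the quadrant $\{i,j\ge0\}$, or of a rectangle in its corner,
has $\tau_0$ at $(0,0)$ and satisfies $\HH$ and $\VV$ at horizontal and
vertical neighbors. A nonhalting run gives a tiling of the quadrant, with the
triple $(a(i-2,j),a(i-1,j),a(i,j))$ at $(i,j)$.

Conversely, consider a tiling of $\{0,\dots,3n\}\times\{0,\dots,n\}$, where
$n\ge1$. Its bottom row spells letters $s_1,\dots,s_{3n}$, which we extend by
zeros to an input $s$. By induction on the rows, the tiling agrees with the
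run on $s$. The head stays in the rectangle, so this run lasts at least $n$
steps. If the state after $n$ steps is unmarked, then row $n$ contains a
waiting tile at a position $i\ge1$.

\subsection{The density equation}

The colors are the tiles and $m+1+J$ further colors
$\rho_0,\dots,\rho_m,\pi_1,\dots,\pi_J$. Put $\beta=1/(3(9+m+J))$. For a
colored graphon $(W,\kappa)$ define
\begin{gather*}
H(v,w)=W(v,w)\one_{(\kappa(v),\kappa(w))\in\HH},\qquad
V(v,w)=W(v,w)\one_{(\kappa(v),\kappa(w))\in\VV},\\
d_H(v)=\frac1\beta\int H(v,w)\,dw,\qquad d_V(v)=\frac1\beta\int V(v,w)\,dw,\\
z_i(v)=\frac1\beta\int_{\kappa(w)=\rho_i}W(v,w)\,dw\qquad(i=0,\dots,m),
\end{gather*}
and let $z=(z_1,\dots,z_m)$. Note that $0\le z_i\le1/\beta$. The {\it defect}
$D=D(W,\kappa;\lambda,\eta)$ is the sum of the following six nonnegative terms,
where $|\cdot|$ is the Euclidean norm:
\begin{align}
&\Bigl(\int_{\kappa(v)=\tau_0}dv-2\beta\Bigr)^2,\tag{D1}\\
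&\int_{\kappa(v)=\tau_0}\bigl[(d_H(v)-1)^2+(d_V(v)-1)^2+|z(v)-\lambda|^2\bigr]\,dv,\tag{D2}\\
&\iint(H+V)(v,w)\bigl[(2d_H(w)-d_H(v))^2+(2d_V(w)-d_V(v))^2\bigr]\,dv\,dw,\tag{D3}\\
&\iint_{\kappa(w)\text{ input}}H(v,w)\,\bigl|z(w)-2z(v)+s(\kappa(w))\bigr|^2\,dv\,dw,\tag{D4}\\
&\int_{\kappa(v)\text{ waiting}}(d_H(v)-z_0(v)-\eta)^2\,dv,\tag{D5}\\
&\iiiint H(v,w)V(v,v')V(w,w')\bigl(1-H(v',w')\bigr)\,dv\,dw\,dv'\,dw'.\tag{D6}
\end{align}
When we expand these, every factor $d_H$, $d_V$ or $z_i$ contributes a new
pendant node, so no multiple edges arise. Hence $D=t(f(\lambda,\eta),W,\kappa)$,
where $f$ is a polynomial whose coefficients are rational colored quantum
graphs.

A small defect yields a long run of $M$.

\begin{lemma}\label{LEM:RUN}
There is an $n_0$ with the following property. If $n\ge n_0$ and
$D(W,\kappa;\lambda,\eta)\le2^{-75n}$, then there is an input $s$ such that
$\|\lambda-\val(s)\|_\infty\le2^{-n}$ and $M$ runs on $s$ for at least $n$
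steps. Furthermore, either the state after $n$ steps is marked, or
$\eta\le2^{-n}$.
\end{lemma}

\begin{proof}
Let $\delta=2^{-5n}$ and $N=\delta^{-3}$, so that $D\le\delta^{15}$. We take
$n_0$ so large that $\delta\le\beta$ and that the estimates below hold.
Consider a $W$-random graph on $N$ nodes, colored by $\kappa$. Call $w$ a
{\it right neighbor} of $v$ if they are adjacent and
$(\kappa(v),\kappa(w))\in\HH$. Define {\it upper neighbors} in the same way
using $\VV$. We claim that with positive probability all of the following
hold.

\smallskip
(i) Some node has color $\tau_0$.

(ii) Each expression that is squared in (D2)--(D5) has norm at most $\delta$,
at every node or pair of neighbors to which the term applies.

(iii) If $w$ is a right neighbor of $v$, and $v'$ and $w'$ are upper neighbors
of $v$ and $w$, respectively, then $w'$ is a right neighbor of $v'$.

(iv) Every node $v$ with $d_H(v)\ge\delta$ has a right neighbor, and every
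node with $d_V(v)\ge\delta$ has an upper neighbor.
\smallskip

By (D1), the color $\tau_0$ has measure at least $\beta$, so (i) fails with
probability at most $(1-\beta)^N$. The four nodes in (iii) have different
residues, so they are distinct, and (D6) is the probability that four given
nodes violate (iii). By Markov's inequality, (ii) or (iii) fails with
probability at most $N^4D/\delta^2\le\delta$. Given a node $v$ with
$d_H(v)\ge\delta$, each other node is a right neighbor of it with probability
$\beta d_H(v)\ge\delta^2$, independently. The same holds for upper neighbors,
so (iv) fails with probability at most $2N(1-\delta^2)^{N-1}$. These three
bounds tend to $0$ as $n\to\infty$, which proves the claim.

Fix a graph satisfying (i)--(iv). We choose nodes $v_{ij}$ for $0\le i\le3n$
and $0\le j\le n$, not necessarily distinct. Let $v_{00}$ have color $\tau_0$,
let $v_{i+1,0}$ be a right neighbor of $v_{i,0}$, and let $v_{i,j+1}$ be an
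upper neighbor of $v_{ij}$. Using (ii) for (D2) and (D3), induction gives
\begin{equation}\label{EQ:HALF}
|d_H(v_{ij})-2^{-i-j}|\le\delta,\qquad|d_V(v_{ij})-2^{-i-j}|\le\delta .
\end{equation}
Since $2^{-i-j}\ge2^{-4n}\ge2\delta$, property (iv) shows that the choices can
always be made. By (iii) and induction on $j$, the node $v_{i+1,j}$ is a right
neighbor of $v_{ij}$ for all $i$ and $j$. So the colors $\kappa(v_{ij})$ form
a tiling. Let $s$ be its input. Then $M$ runs on $s$ for at least $n$ steps.

By (ii) for (D4), the vector $z(v_{i-1,0})$ differs from $(s_i+z(v_{i,0}))/2$
by at most $\delta/2$. By (ii) for (D2), $z(v_{00})$ differs from $\lambda$ by
at most $\delta$. Hence
\[
\|\lambda-\val(s)\|_\infty\le2\delta+2^{-3n}\|z(v_{3n,0})\|_\infty
\le2\delta+2^{-3n}/\beta\le2^{-n}.
\]
Finally, if the state after $n$ steps is unmarked, then some $v_{in}$ with
$i\ge1$ has a waiting color. By (ii) for (D5), and by \eqref{EQ:HALF},
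\[
\eta\le d_H(v_{in})+\delta\le2^{-n-1}+2\delta\le2^{-n}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:FORCE}]
Take $e_0$ and $\Phi$ from Lemma \ref{LEM:COLOR}. Let
$e_1(\lambda,\eta)=\Phi(f(\lambda,\eta))$ and $\nu_j=\beta^{-2}\Phi(F_j)$,
where $F_j$ is an edge with both ends colored $\pi_j$. Given a graphon $W$,
let $\kappa$ be the coloring from Lemma \ref{LEM:COLOR}(a). For $\lambda$ and
$\eta$ in a bounded set, we have
\begin{equation}\label{EQ:DE}
D(W,\kappa;\lambda,\eta)\le|t(e_1(\lambda,\eta),W)|+C'\,t(e_0,W)^{1/2}
\le(C'+1)\,t(e(\lambda,\eta),W)^{1/2},
\end{equation}
where $C'$ does not depend on $W$.

(a) By \eqref{EQ:DE} we have $D=0$, so Lemma \ref{LEM:RUN} gives an input
$s^{(n)}$ for every $n\ge n_0$. A subsequence converges letter by letter to an
input $s$, and $\val(s)=\lambda$. If $M$ halted on $s$, then it would halt
after the same number of steps on all late members of the subsequence, which
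is impossible. So $\lambda\notin O_1$ by (M1).

(b) We may assume that $\eta>0$. Let $n$ be the least integer with $n\ge n_0$
and $2^{-n}<\eta$. If $D\le2^{-75n}$, then Lemma \ref{LEM:RUN} and (M3) give
$\lambda\in O_2$, a contradiction. So
$D>2^{-75n}\ge\min(2^{-n_0},\eta/2)^{75}$. As $\eta\le L$, this is at least a
positive constant times $\eta^{75}$. Now apply \eqref{EQ:DE}.

(c) Choose an input $s$ with $\val(s)=\lambda$. By (M1) the run on $s$ gives a
tiling of the quadrant. If $\lambda\in O_2$, then by (M2) it has only finitely
many waiting tiles. So in both cases we may assume that $\eta\le2^{-i-j}$
whenever the tile at $(i,j)$ is waiting.

Partition $[0,1/3)$ into sets $X_{ij}$ of measure $2\beta\cdot2^{-i-j}$ for
$i,j\ge0$, each colored by the tile at $(i,j)$, and one set of measure $\beta$
for each of the other $m+1+J$ colors. The measures add up to
$(9+m+J)\beta=1/3$. Define a graphon $U$ as follows.
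\begin{itemize}
\item Between $X_{ij}$ and $X_{i+1,j}\cup X_{i,j+1}$ it is $1$.
\item Between $X_{i0}$ and the color $\rho_l$, where $l\ge1$, it is the $l$-th
coordinate of $\val(s_{i+1},s_{i+2},\dots)$.
\item Between a waiting set $X_{ij}$ and the color $\rho_0$ it is
$2^{-i-j}-\eta$.
\item Inside the color $\pi_j$ it is $\omega_j$.
\item Everywhere else it is $0$.
\end{itemize}
Because of the residues, for $v\in X_{ij}$ the functions $H(v,\cdot)$ and
$V(v,\cdot)$ are the indicators of $X_{i+1,j}$ and $X_{i,j+1}$. So
$d_H=d_V=2^{-i-j}$ on $X_{ij}$, and all six terms of the defect vanish. Let
$W_\omega$ be the graphon \eqref{EQ:EXT}. Lemma \ref{LEM:COLOR}(b) gives the
stated densities, and the last assertion can be read off from \eqref{EQ:EXT}.
\end{proof}

\section{Sums of squares among the valid inequalities}

\subsection{Universality}

Given quantum graphs $x_0,\dots,x_d$ and $c\in\R^d$, we write
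$x(c)=x_0+c_1x_1+\dots+c_dx_d$.

\begin{theorem}\label{THM:MAIN}
For every $d\ge1$ there is a $k$ with the following property. Let
$\emptyset\ne A\subseteq B\subseteq\R^d$ be convex sets, with $A$ open and $B$
compact. Then there are quantum graphs $x_0,\dots,x_d$, made of graphs with at
most $k$ nodes and all vanishing at a common graphon, such that

\smallskip
{\rm(a)} $x(c)\ge0$ if and only if $c\in B$;

\smallskip
{\rm(b)} $x(c)\in\Sigma$ if and only if $c\in A$.

\smallskip\noindent
The $x_i$ can be chosen rational if and only if $A$ is effectively open and
$B$ is effectively closed.
\end{theorem}

We need one lemma to produce sums of squares and one to exclude them. The
first shows that a certificate may be used modulo an equation $E=0$, if a
multiple of $E$ is available to pay for this.

\begin{lemma}\label{LEM:LOCAL}
Let $E\in\Sigma$ and $x\ge0$. If $x+E^2r\in\Sigma$ for some quantum graph $r$,
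then $x+E\in\Sigma$.
\end{lemma}

\begin{proof}
Choose $\alpha>0$ so that $g=1-\alpha E>0$. Then $g\in\Sigma$ by Corollary
\ref{COR:STRICT}. Since $1-g^n=\alpha E(1+g+\dots+g^{n-1})$, we have
\[
x+E=g^n(x+E^2r)+E\bigl[1+\alpha(1+g+\dots+g^{n-1})x-g^nEr\bigr].
\]
At every graphon, $0\le g^nE\le1/(\alpha n)$, and $r$ is bounded. So for large
$n$ the bracket is strictly positive, and it belongs to $\Sigma$ by Corollary
\ref{COR:STRICT}. The lemma follows because $\Sigma$ is closed under sums and
products.
\end{proof}

The second lemma is Motzkin's classical argument, with coefficients in a ring.
Let
\[
q(a_1,a_2,a_3)=a_1^2a_2+a_1a_2^2+a_3^3,\qquad p(a_1,a_2,a_3)=a_1a_2a_3 .
\]
For nonnegative arguments $q\ge3p\ge0$, by the inequality of arithmetic and
geometric means.

\begin{lemma}\label{LEM:MOTZ}
Let $S$ be $\R$ or a ring of formal power series over $\R$, and let
$a,b\in S$. If $a\,q(u_1^2,u_2^2,u_3^2)+b\,p(u_1^2,u_2^2,u_3^2)$ is a sum of
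squares in $S[[u_1,u_2,u_3]]$, then $b$ is a sum of squares in $S$.
\end{lemma}

\begin{proof}
In $S$ and in $S[u_1,u_2,u_3]$, a sum of squares vanishes only if all its
terms do. Looking at the terms of lowest degree in $u_1,u_2,u_3$, we see that
the given form equals $\sum_ig_i^2$ with cubic forms $g_i$ over $S$. The
coefficients of
\[
u_1^6,\quad u_2^6,\quad u_1^4u_3^2,\quad u_2^4u_3^2,\quad u_1^2u_3^4,\quad u_2^2u_3^4
\]
in the given form are zero. Taking them in this order, we find that no $g_i$
contains any of the monomials $u_1^3$, $u_2^3$, $u_1^2u_3$, $u_2^2u_3$,
$u_1u_3^2$, $u_2u_3^2$. Among the four remaining cubic monomials, the only
product equal to $u_1^2u_2^2u_3^2$ is the square of $u_1u_2u_3$. So $b$ is the
sum of the squares of the coefficients of $u_1u_2u_3$ in the $g_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:MAIN}]
After an affine change of $c$ with rational coefficients, we may assume that
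$A\supseteq[-2,2]^d$. Let
$A^\circ=\{\mu:\langle\mu,c\rangle\le1\text{ for all }c\in A\}$ be the polar
of $A$, and define $B^\circ$ likewise. Then
$B^\circ\subseteq A^\circ\subseteq[-\frac12,\frac12]^d$, and $0$ is an interior
point of $B^\circ$. By the separation theorem:

\smallskip
(P1) If $c\in A$, then $\langle\mu,c\rangle<1$ for all $\mu\in A^\circ$. If
$c\notin A$, then $\langle\mu,c\rangle=1$ for some $\mu\in A^\circ$.

(P2) If $c\notin B$, then $\langle\mu,c\rangle>1$ for some
$\mu\in{\rm int}\,B^\circ$.

\medskip\noindent{\it Construction.}
Let $O$ be the set from Lemma \ref{LEM:UNIV}. Apply Theorem \ref{THM:FORCE}
with $m=d+2$, $J=d+7$ and
\[
O_i=\{(\theta_1,\theta_2,\xi)\in\R\times\R\times\R^d:\ (\theta_i,\xi)\in O\}\qquad(i=1,2).
\]
These data depend only on $d$. Put $h=(\frac12,\dots,\frac12)\in\R^d$, and
choose $\theta_1,\theta_2\in[0,1]$ with
\[
O^{\theta_1}=\R^d\setminus(A^\circ+h),\qquad O^{\theta_2}={\rm int}\,B^\circ+h .
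\]
We now substitute quantum graphs for the remaining parameters. Define
\begin{gather*}
E=e\bigl((\theta_1,\theta_2,\nu_1,\dots,\nu_d),\nu_{d+1}\bigr),\qquad
y=\nu_{d+1}^{150},\qquad
\ell_c=1-\sum_{i=1}^dc_i\bigl(\nu_i-\tfrac12\bigr),\\
P=p(\nu_{d+2},\nu_{d+3},\nu_{d+4}),\qquad Q=q(\nu_{d+2},\nu_{d+3},\nu_{d+4}),\\
Z=(q-p)(\nu_{d+5},\nu_{d+6},\nu_{d+7}).
\end{gather*}
Then $E,y,P,Q\in\Sigma$, and $Q-P\ge0$ and $Z\ge0$. For a graphon $W$, let
$\mu(W)=(t(\nu_i,W)-\frac12)_{i=1}^d$, so that
$t(\ell_c,W)=1-\langle\mu(W),c\rangle$. The densities of the $\nu_j$ are
nonnegative and bounded, so parts (a) and (b) of Theorem \ref{THM:FORCE} give
a positive integer $C$ such that
\begin{align}
t(E,W)=0\quad&\Longrightarrow\quad\mu(W)\in A^\circ,\label{EQ:A}\\
\mu(W)\notin B^\circ\quad&\Longrightarrow\quad t(y,W)\le C\,t(E,W).\label{EQ:B}
\end{align}
Since $B$ is bounded, there is a positive integer $C_0$ with $\ell_c+C_0\ge0$
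for all $c\in B$. We set
\[
x'(c)=C_0C\,E+C_0\,Q+(\ell_c+Z)\,P+\ell_c\,y,\qquad x(c)=x'(c)+E .
\]
This is affine in $c$. The sets $A$ and $B$ affect only the coefficients, so
the graphs that occur come from a finite list depending only on $d$.

Let $\mu\in A^\circ$, and let $\eta=0$, or let $\mu\in{\rm int}\,B^\circ$ and
$\eta>0$ be small. Apply Theorem \ref{THM:FORCE}(c) with
$\lambda=(\theta_1,\theta_2,\mu+h)$ and
$\omega=(\mu+h,\eta,u_1^2,\dots,u_6^2)$, where $u\in[-1,1]^6$. We get graphons
$W_u$ with $t(E,W_u)=0$ and
\begin{equation}\label{EQ:MODEL}
\begin{split}
t(x(c),W_u)={}&C_0\,q(u_1^2,u_2^2,u_3^2)+\bigl(1-\langle\mu,c\rangle\bigr)\eta^{150}\\
&+\bigl(1-\langle\mu,c\rangle+(q-p)(u_4^2,u_5^2,u_6^2)\bigr)\,p(u_1^2,u_2^2,u_3^2).
\end{split}
\end{equation}
Taking $\mu=0$, $\eta=0$ and $u=0$ gives a graphon at which all the $x(c)$
vanish.

\medskip\noindent{\it Proof of} (a).
Let $c\in B$. Then $C_0Q+(\ell_c+Z)P\ge C_0(Q-P)\ge0$. If
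$\mu(W)\in B^\circ$, then $t(\ell_cy,W)\ge0$. Otherwise
$t(\ell_cy,W)\ge-C_0C\,t(E,W)$ by \eqref{EQ:B}. Hence $x'(c)\ge0$, and so
$x(c)\ge0$.

If $c\notin B$, take $\mu$ from (P2), a small $\eta>0$, and $u=0$. Then
\eqref{EQ:MODEL} is negative.

\medskip\noindent{\it Proof of} (b).
Let $c\in A$. By \eqref{EQ:A} and (P1), the density of $E$ is positive on the
compact set of graphons with $t(\ell_c,W)\le0$. So $\ell_c+KE^2>0$ for a large
constant $K$, and then also $\ell_c+Z+KE^2>0$. Both belong to $\Sigma$ by
Corollary \ref{COR:STRICT}. Therefore
\[
x'(c)+KE^2(P+y)=C_0C\,E+C_0Q+(\ell_c+Z+KE^2)P+(\ell_c+KE^2)y\in\Sigma .
\]
We have shown that $x'(c)\ge0$, so Lemma \ref{LEM:LOCAL} gives
$x(c)\in\Sigma$.

Now let $c\notin A$. Take $\mu\in A^\circ$ with $\langle\mu,c\rangle=1$, and
$\eta=0$. We claim that for every $\sigma\in\Sigma$, the polynomial
$t(\sigma,W_u)$ is a sum of squares in $\R[[u_1,\dots,u_6]]$.

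We use \eqref{EQ:SQ} and the last assertion of Theorem \ref{THM:FORCE}(c). The
domain of integration splits into finitely many pieces such that, on each
piece, the product in front of the square is a nonnegative function of $v$
times a fixed product of factors $u_i^2$ and $1-u_i^2$. The function being
squared is a polynomial in $u$ of bounded degree, whose coefficients are
bounded measurable functions of $v$. So the integral over one piece is that
fixed product times a positive semidefinite quadratic form in finitely many
monomials. Such a form is a sum of squares of polynomials, and $1-u_i^2$ is
the square of a power series. This proves the claim.

Suppose that $x(c)\in\Sigma$. By the claim and \eqref{EQ:MODEL},
\[
C_0\,q(u_1^2,u_2^2,u_3^2)+(q-p)(u_4^2,u_5^2,u_6^2)\,p(u_1^2,u_2^2,u_3^2)
\]
is a sum of squares of power series. Lemma \ref{LEM:MOTZ} with
$S=\R[[u_4,u_5,u_6]]$ shows that $(q-p)(u_4^2,u_5^2,u_6^2)$ is a sum of
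squares in $S$. A second application of the lemma shows that $-1$ is a sum of
squares in $\R$, a contradiction.

\medskip\noindent{\it Rational coefficients.}
Suppose that $A$ is effectively open and $B$ is effectively closed. The
complement of $A^\circ$ is the union of the half-spaces
$\{\mu:\langle\mu,c\rangle>1\}$ over the rational points $c\in A$, so it is
effectively open. Fix an integer $L$ with $B\subseteq[-L,L]^d$. A closed
rational box $X$ lies in ${\rm int}\,B^\circ$ if and only if the compact set
\[
\{c\in[-L,L]^d:\ \max_{\mu\in X}\langle\mu,c\rangle\ge1\}
\]
is disjoint from $B$. This happens if and only if it is covered by finitely
many of the boxes listed for the complement of $B$. So ${\rm int}\,B^\circ$ is
effectively open too. By Lemma \ref{LEM:UNIV} we can choose $\theta_1$ and
$\theta_2$ rational, and then all $x_i$ are rational.

Conversely, suppose that the $x_i$ are rational. The complement of $B$ is the
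union of the half-spaces $\{c:t(x(c),G)<0\}$ over all finite graphs $G$, so it
is effectively open. The rational points of $A$ can be enumerated by searching
for certificates of increasing size. Since $A$ is the union of the interiors
of the simplices spanned by these points, it is effectively open.
\end{proof}

\subsection{Undecidability}

In the first two corollaries, let $\alpha=\sum_{n\in{\cal K}}4^{-n}$, where
${\cal K}\subseteq\{1,2,\dots\}$ is computably enumerable but undecidable.
Then $0<\alpha<1$, and $\alpha$ is the limit of a computable increasing
sequence of rationals. It is not computable, since its digits determine
$\cal K$.

\begin{corollary}\label{COR:SOS}
There are rational quantum graphs $x_0$ and $x_1$ such that $x_0+cx_1$ is
valid and has minimum $0$ for every $c\in[0,1]$, but it is undecidable for
which rational $c\in[0,1]$ it is a sum of squares. For those $c$ for which it
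is, the size of a smallest certificate is not bounded by any computable
function of $c$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{THM:MAIN} with $A=(-1,\alpha)$ and $B=[-1,1]$. Deciding
membership in $\Sigma$ would compute $\alpha$. A computable bound on the size
would make membership decidable.
\end{proof}

The weak Positivstellensatz makes the minimum of a rational quantum graph
computable to any precision. The infimum of a ratio behaves differently.

\begin{corollary}\label{COR:RATIO}
There are rational quantum graphs $x,y\ge0$ such that
$s^*=\max\{s:x-sy\ge0\}$ is not computable. For every computably enumerable
set of valid rational quantum graphs there is an $\eps>0$ such that the set
contains no $x-sy$ with $s>(1-\eps)s^*$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{THM:MAIN} with $A=(-1,0)$ and $B=[-1,1-\alpha]$. Let
$x=x_0$ and $y=x_0-x_1$, which are both valid. For $0\le s<1$ we have
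$x-sy=(1-s)\,x(s/(1-s))$. Hence $s^*=(1-\alpha)/(2-\alpha)$. This number is
positive, is not computable, and is the limit of a computable decreasing
sequence of rationals. So it is not the supremum of a computably enumerable
set of rationals.
\end{proof}

In particular, validity is undecidable on a single line of quantum graphs.
This sharpens the theorem of Hatami and Norin, and the proof does not use
Hilbert's tenth problem. The last corollary shows that the undecidability in
Corollary \ref{COR:SOS} cannot be avoided by strengthening the method.

\begin{corollary}\label{COR:SEP}
There is a $k$ such that no algorithm, given a rational quantum graph made of
graphs with at most $k$ nodes, always halts, accepts all sums of squares, and
accepts only valid quantum graphs.
\end{corollary}

\begin{proof}
Let $S_1$ and $S_2$ be disjoint computably enumerable sets of positive
integers that no decidable set separates. Put $c^{(n)}=(1/n,1/n^2)\in\R^2$ and
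$f_n(c)=c_2-2c_1/n+1/n^2$. Then $f_n(c^{(n)})=0$, while for $j\ne n$,
\[
f_n(c^{(j)})=\Bigl(\frac1j-\frac1n\Bigr)^2\ge\max\Bigl(\frac1{4j^4},\frac1{4n^4}\Bigr).
\]
Let $X_j$ be the open $\ell_\infty$-ball of radius $1/(24j^4)$ around
$c^{(j)}$. On $X_j$, the function $f_n$ differs from $f_n(c^{(j)})$ by at most
$1/(8j^4)$. So $f_n\ge1/(8n^4)$ on $X_j$ whenever $j\ne n$. Let
\[
A={\rm conv}\bigcup_{j\in S_1}X_j,\qquad
B=\{c\in[-2,2]^2:\ f_n(c)\ge1/(8n^4)\text{ for all }n\in S_2\}.
\]
Then $A$ is effectively open, $B$ is effectively closed, and $A\subseteq B$.
Take the rational family given by Theorem \ref{THM:MAIN}. The quantum graph
$x(c^{(n)})$ is a sum of squares for $n\in S_1$, and it is not valid for
$n\in S_2$. An algorithm as in the statement would separate $S_1$ from $S_2$.
\end{proof}

For example, it is undecidable whether a rational quantum graph $x$ satisfies
$\sigma x=\sigma'$ with $\sigma,\sigma'\in\Sigma$ and $\sigma\ne0$, since every
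such $x$ is valid \cite{HN}. The same goes for provability in Razborov's
Cauchy--Schwarz calculus \cite{Raz}, and in every sound extension of it.

\begin{thebibliography}{99}

\bibitem{BRST1} G.~Blekherman, A.~Raymond, M.~Singh and R.~R.~Thomas: Simple
graph density inequalities with no sum of squares proofs, arXiv:1812.08820.

\bibitem{BRST2} G.~Blekherman, A.~Raymond, M.~Singh and R.~R.~Thomas:
Tropicalization of graph profiles, arXiv:2004.05207.

\bibitem{BRW} G.~Blekherman, A.~Raymond and F.~Wei: Undecidability of
polynomial inequalities in weighted graph homomorphism densities,
arXiv:2207.12378.

\bibitem{CLMW} H.~Chen, Y.~Lin, J.~Ma and F.~Wei: Undecidability of polynomial
inequalities in tournaments, arXiv:2412.04972.

\bibitem{CKM} J.~W.~Cooper, D.~Kr\'al' and T.~L.~Martins: Finitely forcible
graph limits are universal, arXiv:1701.03846.

\bibitem{FLS} M.~Freedman, L.~Lov\'asz and A.~Schrijver: Reflection
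positivity, rank connectivity, and homomorphism of graphs,
{\it J. Amer. Math. Soc.} {\bf 20} (2007), 37--51.

\bibitem{GKV} R.~Glebov, D.~Kr\'al' and J.~Volec: Compactness and finite
forcibility of graphons, arXiv:1309.6695.

\bibitem{GKL} A.~Grzesik, D.~Kr\'al' and L.~M.~Lov\'asz: Elusive extremal
graphs, arXiv:1807.01141.

\bibitem{HN} H.~Hatami and S.~Norin: Undecidability of linear inequalities in
graph homomorphism densities, {\it J. Amer. Math. Soc.} {\bf 24} (2011),
547--565.

\bibitem{LL} H.~Li and X.~Liu: Turing universality, computability, and
incompleteness in hypergraph Tur\'an theory, arXiv:2609.04295.

\bibitem{Lov} L.~Lov\'asz: {\it Large Networks and Graph Limits}, Amer. Math.
Soc., 2012.

\bibitem{LSz} L.~Lov\'asz and B.~Szegedy: Random graphons and a weak
Positivstellensatz for graphs, {\it J. Graph Theory} {\bf 70} (2012),
214--225.

\bibitem{NT} T.~Netzer and A.~Thom: Positivstellens\"atze for quantum
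multigraphs, arXiv:1310.6903.

\bibitem{Raz} A.~A.~Razborov: Flag algebras, {\it J. Symbolic Logic} {\bf 72}
(2007), 1239--1282.

\bibitem{Sch} C.~Scheiderer: Sums of squares on real algebraic surfaces,
{\it Manuscripta Math.} {\bf 119} (2006), 395--410.

\end{thebibliography}

\end{document}
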